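\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{teo}[lm]{Theorem}
\newtheorem{coro}[lm]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}[lm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title[H\"older continuity of the flux]{H\"older continuity of the flux\\ for local minimizers\\ of widely degenerate anisotropic functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the functional $\sum_i p_i^{-1}\int(|u_{x_i}|-\delta_i)_+^{p_i}\,dx$, with $p_i>2$ and $\delta_i\ge0$. We prove that for every bounded local minimizer the functions $(|u_{x_i}|-\delta_i)_+$, and the associated flux, are locally H\"older continuous. The result holds in every dimension and for arbitrarily spread exponents. The H\"older exponent does not depend on the thresholds $\delta_i$.
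\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\Omega\subset\R^N$ be open, $N\ge 2$, and let $\mathbf p=(p_1,\dots,p_N)$. The subject of this paper is the functional
\begin{equation}\label{model}
\mathfrak F(u;\Omega')=\sum_{i=1}^N\frac1{p_i}\int_{\Omega'}(|u_{x_i}|-\delta_i)_+^{p_i}\,dx+\int_{\Omega'}f\,u\,dx,\qquad \Omega'\Subset\Omega,
\end{equation}
defined for $u\in W^{1,1}_{\rm loc}(\Omega)$ with $u_{x_i}\in L^{p_i}_{\rm loc}(\Omega)$. We set
\[
a_i(s)=(|s|-\delta_i)_+^{p_i-1}\,\mathrm{sign}\,s,\qquad V_i(s)=(|s|-\delta_i)_+^{p_i/2}\,\mathrm{sign}\,s.
\]
Local minimizers are weak solutions of
\begin{equation}\label{eq}
\sum_{i=1}^N\big(a_i(u_{x_i})\big)_{x_i}=f.
\end{equation}
The problem comes from congested transport on a fine rectangular network \cite{BC}. There, the {\it flux} $(a_1(u_{x_1}),\dots,a_N(u_{x_N}))$ represents the optimal traffic flow. Ellipticity is lost as soon as one derivative $u_{x_i}$ enters $[-\delta_i,\delta_i]$. If $f=0$, every function with $|u_{x_i}|\le\delta_i$ for all $i$ is a minimizer. Thus, beyond Lipschitz continuity, regularity can only be expected for quantities such as $V_i(u_{x_i})$.

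Brasco, Leone, Pisante and Verde \cite{BLPV} proved that $V_i(u_{x_i})\in W^{1,2}_{\rm loc}$ for bounded minimizers, when the $p_i$ take two values in a suitable range. They also obtained Lipschitz continuity for $N=2$, extending \cite{BBJ}. In higher dimension, Lipschitz continuity is proved in \cite{BBLV} for equal exponents, and in \cite{BB2} for bounded minimizers with $\delta_i=0$. See also \cite{De,LOS}. Here we deal with the next question, the continuity of the flux and its modulus.

\subsection{Main results}
Throughout the paper we assume that
\begin{equation}\label{exponents}
\text{for each $i$, either $p_i>2$ and $\delta_i\ge0$, or $p_i=2$ and $\delta_i=0$.}
\end{equation}

\begin{teo}[H\"older continuity of the flux]\label{main}
There exists $\alpha=\alpha(N,\mathbf p)\in(0,1)$ with the following property. Let $u$ be a local minimizer of \eqref{model}, and suppose that
\begin{itemize}
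\item[(a)] either $f=0$ and $u\in L^\infty_{\rm loc}(\Omega)$,
\item[(b)] or $f\in L^\infty_{\rm loc}(\Omega)$ and $u$ is locally Lipschitz.
\end{itemize}
Then $u$ is locally Lipschitz and $V_i(u_{x_i})\in C^{0,\alpha}_{\rm loc}(\Omega)$ for $i=1,\dots,N$. For every ball $B_{2R}\Subset\Omega$,
\[
\|V_i(u_{x_i})\|_{C^{0,\alpha}(B_{R/4})}\le C\big(N,\mathbf p,\delta_1,\dots,\delta_N,R,\|u\|_{L^\infty(B_{2R})},\|f\|_{L^\infty(B_{2R})}\big).
\]
In particular, the flux and the functions $(|u_{x_i}|-\delta_i)_+$ are locally H\"older continuous.
\end{teo}

For equal exponents, local minimizers are locally Lipschitz when $f\in W^{1,h}_{\rm loc}$ with $h>N/2$, see \cite[Theorem 1.1]{BBLV}. Hence no a priori assumption on $u$ is needed in that case.

\begin{coro}
Let $p_1=\dots=p_N>2$ and $f\in W^{1,h}_{\rm loc}(\Omega)$ with $h>N$. Then the flux of every local minimizer of \eqref{model} is locally H\"older continuous.
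\end{coro}

\begin{oss}[Comparison with previous results]
If all the $\delta_i$ vanish, Theorem \ref{main} says that $\nabla u$ is H\"older continuous. In the plane, $C^1$ regularity for this case is due to Bousquet and Brasco \cite{BB1} and to Lindqvist and Ricciotti \cite{LR}. H\"older estimates in the plane, for equal exponents, have just appeared in \cite{P1,P2}. We are not aware of a published modulus of continuity for the flux of \eqref{model} when $N\ge3$.

If the integrand degenerates only on a {\it bounded} convex set, the gradient is continuous outside that set \cite{SV,CF,BDGP,St}. Those proofs need uniform ellipticity away from the set, which fails for \eqref{model}. They also do not give a H\"older modulus, see \cite[Remark 3.8]{St}.
\end{oss}

\begin{oss}[Limitations]
When the exponents are far apart, minimizers may be unbounded, so the assumption in (a) cannot be dropped. We refer to \cite{FS} for conditions that guarantee it. The exponent $\alpha$ is obtained by contradiction and is not explicit. Our proof does not cover indices with $p_i=2$ and $\delta_i>0$.
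\end{oss}

\subsection{Some comments on the proof}
We measure how far $u$ is from being affine by a {\it height} $\varepsilon$, in the units of $V_i$. The key fact is Proposition \ref{key}: if flatness fails at height $\varepsilon$, then it also fails at height $2\varepsilon$, at a nearby point and at a comparable scale. Iterating this gives the theorem.

The difficulty is that a blow-up at height $\varepsilon$ turns $\delta_i$ into $\delta_i\,\varepsilon^{-2/p_i}$, which is unbounded. The rescaled solutions are not equicontinuous. They split into regions that behave independently of each other, and the volume of such a region is not under control. For this reason we use the comparison principle rather than integral estimates in $\R^N$. The cones $\sum_i\delta_i|x_i|$ carry no flux, and they let us work on a single coordinate subspace.

We argue by induction on the number of degenerate directions. In the blow-up, we maximize a convex function $\Psi$ of the slope among the points at which $u$ is not affine. Near the maximum, a two-point Hopf lemma shows that a further direction is nondegenerate, so that the induction hypothesis applies. The function $\Psi$ grows like $(|s|-\delta_i)_+^{q_i}$ with $1<q_i<p_i/2$. This choice makes the remaining directions negligible, and it is the reason for requiring $p_i>2$.

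Several ingredients are borrowed. The doubling of variables with a reflection is the method of Ishii and Lions \cite{IL}, used for orthotropic equations by Demengel \cite{De}. The use of one-point slopes is modeled on comparison with cones \cite{CEG}. Lemma \ref{improve} follows the small perturbation scheme of Savin \cite{Sa}. Localizing the gradient by means of convex functions is the strategy of \cite{CF,Mo}.

\subsection{Plan of the paper}
Section \ref{s2} introduces flatness. In Section \ref{s3} we state the key proposition and set up the blow-up. Its proof is completed in Section \ref{s4}. Theorem \ref{main} is deduced in Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Notation}
For $S\subset\{1,\dots,N\}$, we denote by $\R^S$ the span of the corresponding coordinate directions, and by $h_S$ the projection of $h$ on it. We write
\[
|h|_\delta=\sum_i\delta_i\,|h_i|,\qquad V(\xi)=(V_1(\xi_1),\dots,V_N(\xi_N)),\qquad \|\xi\|=\max_i|\xi_i|.
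\]
A {\it solution} is a Lipschitz weak solution of \eqref{eq}.

\subsection{Test functions}
Given $T\subset\{1,\dots,N\}$ and $\tau>0$, we set
\[
\beta_\tau(x_T)=\sum_{i\in T}\Big(\delta_i\,|x_i|+\frac{\tau}{p_i'}\,\Big|\frac{x_i}{\tau}\Big|^{p_i'}\Big),\qquad\text{so that}\quad a_i(\partial_i\beta_\tau)=\frac{x_i}\tau.
\]

\begin{lm}\label{test}
Let $u$ be a solution, $J$ the complement of $T$, and $\varphi\in C^2(\R^J)$. If $u-\varphi-\beta_\tau$ has a local maximum at $x^0$, then
\[
\sum_{i\in J}a_i'(\varphi_{x_i})\,\varphi_{x_ix_i}\ge-\frac N\tau-\|f\|_\infty\qquad\text{at }x^0.
\]
The symmetric statement holds at a local minimum of $u-\varphi+\beta_\tau$.
\end{lm}
\begin{proof}
Suppose not, and let $\iota>0$ be small. Add $\iota\,|x_J-x_J^0|^2$ to $\varphi$. Replace the $i$-th summand of $\beta_\tau$ by a primitive of $s\mapsto a_i^{-1}(s/\tau+\iota\,(s-x_i^0))$. We obtain a Lipschitz function $\Phi$ such that $u-\Phi$ has a strict local maximum at $x^0$, and $\sum_i(a_i(\Phi_{x_i}))_{x_i}<-\|f\|_\infty$ near $x^0$. Take $\ell$ slightly below this maximum and test with $w=(u-\Phi-\ell)_+$ near $x^0$. This gives $\sum_i\int(a_i(u_{x_i})-a_i(\Phi_{x_i}))\,w_{x_i}\,dx<0$, against the monotonicity of the $a_i$.
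\end{proof}

\subsection{Flatness}
Given a {\it slope} $\xi\in\R^N$, a {\it height} $\varepsilon>0$ and a {\it scale} $\mu>0$, we define
\begin{gather*}
K(\xi,\varepsilon)=\{\zeta:\|V(\zeta)-V(\xi)\|\le\varepsilon\},\qquad g_i(\xi,\varepsilon)=\varepsilon\,\max\{|V_i(\xi_i)|,\varepsilon\}^{\frac2{p_i}-1},\\
Q(\xi,\varepsilon,\mu)=\{h:|h_i|\le\mu/g_i(\xi,\varepsilon)\text{ for every }i\}.
\end{gather*}
The set $K(\xi,\varepsilon)$ is a product of intervals $K_i$. If $|V_i(\xi_i)|\le\varepsilon$, then $K_i\supset[-\delta_i,\delta_i]$.

Let $u:\R^N\to\R$ be Lipschitz. A point $z$ is {\it $(\xi,\varepsilon,\mu)$-flat} if
\[
\min_{\zeta\in K(\xi,\varepsilon)}\zeta\cdot h-\mu\le u(z+h)-u(z)\le\max_{\zeta\in K(\xi,\varepsilon)}\zeta\cdot h+\mu\qquad\text{for every }h\in Q(\xi,\varepsilon,\mu).
\]
It is {\it $(\varepsilon,\mu)$-flat} if this holds for some $\xi$. We fix $M=2^{\max_ip_i}$.

\begin{lm}\label{flat}
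Let $z$ be $(\xi,\varepsilon,\mu)$-flat.
\begin{itemize}
\item[(i)] The point $z$ is $(\xi,\varepsilon',\mu)$-flat for $\varepsilon'\ge\varepsilon$. It is $(\xi',2\varepsilon,\mu)$-flat for $\xi'\in K(\xi,\varepsilon)$.
\item[(ii)] If $z$ is also $(\xi',\varepsilon,\mu')$-flat and $\mu/2\le\mu'\le2\mu$, then $\|V(\xi')-V(\xi)\|\le C(\mathbf p)\,\varepsilon$.
\item[(iii)] If $z'-z\in Q(\xi,\varepsilon,\mu/2)$ and $|u(z')-u(z)|+\max_{K(\xi,\varepsilon)}|\zeta\cdot(z'-z)|\le\mu$, then $z'$ is $(\xi,M\varepsilon,2\mu)$-flat.
\end{itemize}
\end{lm}
\begin{proof}
In (i), the set $K$ increases and the box $Q$ decreases. For (iii), use $g_i(\xi,M\varepsilon)\ge4\,g_i(\xi,\varepsilon)$.

For (ii), fix $i$ and suppose that $g:=g_i(\xi,\varepsilon)\ge g_i(\xi',\varepsilon)$. Take an increment of length $\mu/(2g)$ in the $i$-th direction. It shows that $K_i(\xi,\varepsilon)$ and $K_i(\xi',\varepsilon)$ are at distance at most $6g$. On the $6g$-neighborhood of $K_i(\xi,\varepsilon)$ we have $V_i'\le C\varepsilon/g$, and the claim follows.
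\end{proof}

A quadruple $(z,\xi,\varepsilon,\mu)$ is {\it bad} if $z$ is $(\xi,M\varepsilon,\mu')$-flat for some $\mu'\in[\mu/2,2\mu]$, but $z$ is not $(\varepsilon,\mu)$-flat.

\section{A general scheme for improving flatness}\label{s3}

\begin{prop}[Bad quadruples propagate]\label{key}
For every $k\in\{0,\dots,N\}$ there exists $L=L_k(N,\mathbf p)\ge2$ with the following property. Let $(z,\xi,\varepsilon,\mu)$ be bad for $u$. Suppose that $u$ is a solution in $z+Q(\xi,\varepsilon,L\mu)$, with $|f|\le\varepsilon^2/(L\mu)$ there. Suppose also that at most $k$ indices satisfy both $p_i>2$ and $|V_i(\xi_i)|\le L\varepsilon$. Then there is a bad quadruple $(z',\xi',2\varepsilon,\mu')$ with
\[
z'\in z+Q(\xi,\varepsilon,L\mu),\qquad \|V(\xi')-V(\xi)\|\le L\varepsilon,\qquad \mu/L\le\mu'\le L\mu.
\]
\end{prop}

The proof is by induction on $k$, and it occupies this section and the next one.

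\subsection{Blow-up}
Assume the statement for $k-1$, if $k\ge1$. Suppose that for $k$ it fails with $L=n$, for every $n\ge 2$. Let $u_n$ and $(z_n,\xi_n,\varepsilon_n,\mu_n)$ be counterexamples; the thresholds may depend on $n$. We fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $n$, and the words ``almost all $n$'', refer to it.

Let $I$ be the set of indices such that $p_i=2$ or $|V_i(\xi_{n,i})|/\varepsilon_n\to\infty$. Its complement $D$ has at most $k$ elements. Put $\gamma_i=g_i(\xi_n,\varepsilon_n)$ for $i\in I$, and $\gamma_i=\varepsilon_n^{2/p_i}$ for $i\in D$. We replace $u_n$ by
\[
x\mapsto\frac{u_n(z_n+h)-u_n(z_n)-\xi_{n}\cdot h_I}{\mu_n},\qquad h_i=\frac{\mu_n\,x_i}{\gamma_i},
\]
and we divide heights by $\varepsilon_n$ and scales by $\mu_n$. The new functions solve equations of the form \eqref{eq} on cubes that exhaust $\R^N$, with $|f|\le1/n$.

For $i\in D$, the functions $a_i,V_i,g_i$ keep their form, with $\delta_i/\gamma_i$ in place of $\delta_i$. We still call this threshold $\delta_i$; {\it it may tend to infinity}. For $i\in I$, we set $\delta_i=0$, and we measure $a_i$ and $V_i$ from their values at $\xi_{n,i}$. Then
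\begin{equation}\label{linear}
a_i(s)\to(p_i-1)\,s\ \text{ in }C^2_{\rm loc},\qquad V_i(s)\to\frac{p_i}2\,s,\qquad g_i(\zeta,\varepsilon)\to\varepsilon,\qquad i\in I,
\end{equation}
locally uniformly. We choose $A_n\to\infty$ so slowly that
\begin{equation}\label{slow}
\sup_{|s|\le A_n^2}\big(|a_i'(s)-(p_i-1)|+A_n\,|a_i''(s)|\big)\to0,\qquad i\in I.
\end{equation}

From now on we drop the index $n$ and use the following conventions.
\begin{itemize}
\item A {\it point}, or an increment, is a bounded sequence in $\R^N$. A {\it slope} is a sequence $\zeta$ such that $V(\zeta)$ is bounded. Heights, scales and times are sequences with a positive finite limit. A {\it state} is a quadruple made of a point, a slope, a height and a scale.
\item A property holds if it holds for almost all $n$. We write $X\preceq Y$ if $\lim_n(X_n-Y_n)\le0$. If such a relation holds for all points in a bounded set, then it holds uniformly there, as one sees by choosing the worst point for each $n$.
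\item Constants are real numbers, independent of $n$.
\end{itemize}
Our assumptions give three facts.
\begin{itemize}
\item[(F1)] There is no bad state of height $2$.
\item[(F2)] The origin is not $(1,1)$-flat. It is $(\zeta,M,\mu)$-flat for some slope $\zeta$ and some $\mu\in[1/2,2]$.
\item[(F3)] The case $k-1$ of Proposition \ref{key} applies to every bad state $(w,\zeta,\varepsilon,\mu)$ such that $|V_j(\zeta_j)|>L_{k-1}\,\varepsilon$ for some $j\in D$.
\end{itemize}
The notions introduced below are invariant under translations, reflections of the coordinates, the change $u\mapsto-u$, and the dilations $u\mapsto u(r\,\cdot)/r$. They are also invariant under the addition of a linear function of $x_I$ with bounded coefficients.

\subsection{Tame points and perfect points}
A point $w$ is {\it tame} if it is $(\zeta,2,\mu)$-flat for some slope and some scale. By (F1), it is then flat with height $2$ at every scale. By Lemma \ref{flat}(ii), $V(\zeta)$ changes by at most $C$ when the scale is doubled.

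Put $e(\zeta)=\max_i(|\zeta_i|-\delta_i)_+$, and let $e(w)$ be its value for a slope of $w$ at scale $1$. If $w$ is $(\zeta,2,\mu)$-flat, then
\begin{equation}\label{tame}
|u(w+h)-u(w)|\le|h|_\delta+C\,(1+e(\zeta))\,|h|+\mu\qquad\text{for }|h|\le\mu/3.
\end{equation}
Taking $\mu$ comparable to $|h|$, we get
\begin{equation}\label{modulus}
|u(w+h)-u(w)|\preceq|h|_\delta+C\,(1+e(w))\,|h|\,\big(1+\big|\log|h|\big|\big).
\end{equation}

A point $w$ is {\it perfect} if there is a slope $\zeta$ such that $w$ is $(\zeta,\varepsilon,\mu)$-flat for all heights and all scales. Let $S$ consist of $I$ and of those $i\in D$ with $\lim_n V_i(\zeta_i)\ne0$. Then perfection amounts to
\begin{equation}\label{perfect}
|u(w+h)-u(w)-\zeta\cdot h_S|\preceq|h-h_S|_\delta\qquad\text{for every increment }h.
\end{equation}
In particular, all points of $w+\R^S$ are perfect. By (F1) and (F2), the origin is tame and is not perfect.

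The induction hypothesis is only used in the next lemma.

\begin{lm}\label{chain}
There is a constant $C_1$ with the following property. Let $\zeta$ be a slope with $|V_j(\zeta_j)|\ge C_1\varepsilon$ for some $j\in D$. Suppose that no bad state of height $\varepsilon$ has its slope in $K(\zeta,C_1\varepsilon/2)$. Then every $(\zeta,\varepsilon,\mu)$-flat point is perfect.
\end{lm}
\begin{proof}
Suppose that there is a bad state of height $2^{-i}\varepsilon$ with slope in $K(\zeta,C_1\varepsilon/4)$. Applying (F3) $i$ times, we reach a bad state of height $\varepsilon$. In the process, $V$ of the slope changes by at most $L_{k-1}\,\varepsilon$ in total. For $C_1\ge4L_{k-1}$ this contradicts the hypothesis. So no such state exists.

Let $w$ be $(\zeta,\varepsilon,\mu)$-flat and let $C_1$ be large. Inductively, $w$ is $(\zeta^i,2^{-i}\varepsilon,\mu)$-flat with $\|V(\zeta^{i+1})-V(\zeta^i)\|\le C\,2^{-i}\varepsilon$. Hence there is $\zeta^\infty\in K(\zeta,C_1\varepsilon/8)$ such that $w$ is $(\zeta^\infty,\varepsilon',\mu)$-flat for every $\varepsilon'>0$.

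Now let $\mu'\in[\mu/2,2\mu]$. The states $(w,\zeta^\infty,2^{-i}\varepsilon,\mu')$ are not bad. By Lemma \ref{flat}, $w$ is then $(\zeta^\infty,C\,2^{-i}\varepsilon,\mu')$-flat for every $i$. Repeating this step, we reach all scales.
\end{proof}

Two points $w,w'$ are {\it $r$-linked} if
\[
|w'-w|\le r\qquad\text{and}\qquad|u(w')-u(w)|\ge|w'-w|_\delta-r.
\]
They are {\it linked} if this holds for some real $r$. Points whose difference lies in $\R^I$ are always linked.

\begin{lm}\label{link}
If $w$ is tame and $w'$ is $r$-linked to $w$, then $w'$ is tame and $e(w')\le C(r)\,(1+e(w))$.
\end{lm}
\begin{proof}
We may assume that $r\ge1$ and $u(w')-u(w)\ge|w'-w|_\delta-r$. Let $\mu$ be a large multiple of $r$. Let $w$ be $(\zeta^0,2,\mu)$-flat and put $e_0=e(\zeta^0)$.

Suppose that a point $z$ of the segment $[w,w']$ is $(\zeta,2,\mu)$-flat, and put $e=e(\zeta)$. We apply \eqref{tame} at $z$ with $h=w'-z$, and obtain
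\[
u(z)\ge u(w)+|z-w|_\delta-C\,(e\,r+\mu).
\]
If $e$ is large, choose an index $i$ at which the maximum defining $e$ is attained. Let $h$ be the increment of length $\mu/6$ in the $i$-th direction, with the sign of $\zeta_i$. Flatness at $z$ and \eqref{tame} at $w$ give, respectively,
\[
u(z+h)\ge u(z)+|h|_\delta+\frac{e\,\mu}6-C\mu,\qquad u(z+h)\le u(w)+|z-w|_\delta+|h|_\delta+C\,(1+e_0)\,\mu.
\]
Since $\mu/r$ is large, the three inequalities yield $e\le C\,(1+e_0)$.

Now fix $n$ and move $z$ from $w$ to $w'$, in steps so small that Lemma \ref{flat}(iii) applies. By (F1), each new point is $(2,\mu)$-flat. Its value of $e$ exceeds the previous one by at most a constant. The estimate above then brings it back below $C\,(1+e_0)$. All slopes met in this way lie in a range independent of $n$. Hence the argument is valid for almost all $n$, whatever the number of steps.
\end{proof}

\subsection{The top level}
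For $i\in D$ we fix $q_i\in(1,p_i/2)$, and we define
\[
\Psi(\zeta)=\sum_{i\in D}(|\zeta_i|-\delta_i)_+^{q_i}.
\]
The Legendre transform of $\Psi$ on $\R^D$ is $\Psi^*(h)=|h|_\delta+\Psi_0^*(h)$, where $\Psi_0^*(h)=\sum_{i\in D}c_i\,|h_i|^{q_i'}$. The {\it level} $\lambda(w)$ of a tame point is the least $\lambda\ge0$ such that
\begin{equation}\label{level}
|u(w+h)-u(w)|\preceq t\,\lambda+t\,\Psi^*(h/t)\qquad\text{for all $t>0$ and all increments $h\in\R^D$.}
\end{equation}

Let $w$ be tame and not perfect. By (F1) and Lemma \ref{chain} with $\varepsilon=2$, its slopes at all scales satisfy $|V_j(\zeta_j)|\le2C_1$ for $j\in D$. Thus $|u(w+h)-u(w)|\preceq|h|_\delta+C|h|$ for $h\in\R^D$. It follows that
\[
\lambda_*:=\sup\{\lambda(w):w\text{ is tame and not perfect}\}<\infty.
\]
We call a tame point {\it low} if $\lambda(w)\le\lambda_*$. At a low point,
\begin{equation}\label{lip}
|u(w+h)-u(w)|\preceq|h|_\delta+C\,|h|\qquad\text{for }h\in\R^D.
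\end{equation}
In particular, the part of $e(w)$ that comes from $D$ is bounded by a constant.

\begin{lm}\label{low}
{\rm(i)} A point linked to a low point is low.

{\rm(ii)} Suppose that $u(x)-u(y)\ge|x-w|_\delta+|w-y|_\delta-C$. Then $w$ is low if and only if $x$ and $y$ are both low.
\end{lm}
\begin{proof}
(i) Let $w'$ be low and let $w$ be linked to it, say with $u(w)-u(w')\ge|w-w'|_\delta-r$. By Lemma \ref{link}, $w$ is tame. If $\lambda(w)>\lambda_*$, then $w$ is perfect. By \eqref{perfect} and Young's inequality, its slope $\zeta$ satisfies $\lim_n\Psi(\zeta)\ge\lambda(w)>\lambda_*$. Take $h=(w-w')_D+t\,\nabla\Psi(\zeta)$. Again by \eqref{perfect},
\[
u(w'+h)-u(w')\succeq t\,\Psi(\zeta)+t\,\Psi^*(h/t)-C,
\]
with $C$ independent of $t\ge1$. For large $t$ this contradicts $\lambda(w')\le\lambda_*$.

(ii) In either case, \eqref{tame} gives $u(x)-u(w)\le|x-w|_\delta+C$ and $u(w)-u(y)\le|w-y|_\delta+C$. Hence $x$ and $y$ are both linked to $w$, and (i) applies.
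\end{proof}

By Lemma \ref{low}(i) and \eqref{modulus}, at a low point the inequality \eqref{level} holds with $\lambda=\lambda_*$ whenever $\lim_nh_I=0$, with $\Psi^*$ evaluated at $h_D/t$.

\begin{lm}\label{harmonic}
Let $D=B\cup T$ be a partition. Consider a sequence of solutions $u^j$ with $f\to0$ uniformly and satisfying \eqref{linear}. Let $\zeta^j$ be slopes with $V(\zeta^j)$ bounded. Suppose that, locally uniformly,
\[
|u^j(x)-\psi(x_I)-\zeta^j\cdot x_B|\le|x_T|_\delta+o(1),
\]
where $\psi$ is continuous and $|\psi(x_I)|\le C\,(1+|x_I|^{3/2})$. Then $\psi$ is affine.
\end{lm}
\begin{proof}
Let $\varphi$ touch $\psi$ strictly from above at $x_I^0$, and let $\kappa>0$. The function
\[
u^j-\varphi(x_I)-\zeta^j\cdot x_B-\kappa\,|x_B|^2-\beta_{1/\kappa}(x_T)
\]
has local maxima converging to $(x^0_I,0,0)$. Lemma \ref{test} gives $\sum_{i\in I}(p_i-1)\,\varphi_{x_ix_i}(x_I^0)\ge-C\kappa$. We let $\kappa\to0$ and argue in the same way from below. Thus $\sum_{i\in I}(p_i-1)\,\psi_{x_ix_i}=0$, and Liouville's theorem applies.
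\end{proof}

Suppose that $\lambda_*=0$. All points $w\in\R^I$ are low. Letting $t\to\infty$ in \eqref{level}, we get $|u(w+h)-u(w)|\preceq|h|_\delta$ for $h\in\R^D$. By \eqref{modulus} and Lemma \ref{link}, the function $\psi=\lim_nu|_{\R^I}$ is continuous and grows at most like $r\log r$. By Lemma \ref{harmonic} with $B=\emptyset$, it is affine. So the origin is perfect, a contradiction. This settles the case $k=0$, and {\it from now on $\lambda_*>0$}.

\section{Analysis near the top level}\label{s4}

\subsection{Almost extremal segments}
We choose tame points $z^j$ that are not perfect, together with $h^j\in\R^D$ and $t_j>0$, such that \eqref{level} fails for $\lambda=\lambda_*-1/j$. By \eqref{lip}, the vectors $\lim_nh^j/t_j$ are bounded. We pass to a subsequence and change signs, so that $u(z^j+h^j)>u(z^j)$ and these vectors converge to some $v\in\R^D$ with $v_i\ge0$. Since $z^j$ is low,
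\[
\lambda_*+\Psi_0^*(v)\le s\,\lambda_*+s\,\Psi_0^*(v/s)\qquad\text{for every }s>0.
\]
Differentiation at $s=1$ gives $\lambda_*=v\cdot\nabla\Psi_0^*(v)-\Psi_0^*(v)$. In particular $v\ne0$. We set
\[
B=\{i\in D:v_i>0\},\qquad T=D\setminus B,\qquad J=I\cup B.
\]
Define $\xi^*\in\R^B$ by $\xi_i^*=\delta_i+\partial_i\Psi_0^*(v)$. Then
\[
\nabla\Psi(\xi^*)=v,\qquad\Psi(\xi^*)=\lambda_*,\qquad\xi^*\cdot v=\lambda_*+\Psi^*(v).
\]
Constants may now depend on $v$ and $\lambda_*$.

A pair $(y,t)$ is an {\it $\eta$-segment} if $y$ is low and
\[
u(y+tv/2)-u(y-tv/2)\succeq t\,(\xi^*\cdot v-\eta).
\]
We claim that
\begin{equation}\label{exist}
\text{for every $\eta>0$ there is an $\eta$-segment $(y,t)$ such that $y-tv/2$ is not perfect.}
\end{equation}
Indeed, choose $t=(1-o(1))\,t_j$ so that $t\,v_i\le h^j_i$ for $i\in B$. The point $z^j+h^j$ is linked to $z^j$, hence it is low. We apply \eqref{lip} there with the increment $tv-h^j$, whose length is $o(t)$. This gives $u(z^j+tv)-u(z^j)\succeq t\,(\xi^*\cdot v-o(1))$ as $j\to\infty$. The midpoint $z^j+tv/2$ is low by Lemma \ref{low}.

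We next record the form in which \eqref{level} will be used. Let $\xi\in\R^J$ be a slope with $|\xi_B-\xi^*|\le c_0$, where $c_0$ is small. Put $v_\xi=\nabla\Psi(\xi)$ and $Y(\xi)=\lambda_*-\Psi(\xi)$. Let $w$ be low, $\lim_nh_I=0$ and $|h_B-tv_\xi|\le c_0t$. A Taylor expansion of $\Psi^*$ at $v_\xi$ gives
\begin{equation}\label{cone}
\pm\big(u(w\pm h)-u(w)\big)\preceq\xi\cdot h_B+t\,Y(\xi)+C\,\frac{|h_B-tv_\xi|^2}t+|h_T|_\delta+t\,\Psi_0^*(h_T/t).
\end{equation}

Finally, we fix $b>0$ with $b<1/q_i-2/p_i$ for all $i\in D$. For small $\eta>0$ we set
\[
\tau=\eta^{-1-b},\qquad\beta^\eta=\beta_\tau,\qquad P_\eta=\{x_T:|x_i|\le\eta^{1-b-2/p_i}\text{ for }i\in T\}.
\]
A direct computation shows that, as $\eta\to0$,
\begin{equation}\label{window}
\begin{gathered}
1/\tau=o(\eta),\qquad\Psi_0^*=o(\eta)\ \text{ on }P_\eta,\qquad\beta^\eta-|\cdot|_\delta\ge c\,\eta^{1-b}\ \text{ on }\partial P_\eta,\\
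\beta^\eta(x_T)-|x_T|_\delta=o(\eta)\quad\text{if }|x_i|\le C\,\eta^{1-2/p_i}\text{ for }i\in T.
\end{gathered}
\end{equation}
This is where $q_i<p_i/2$ is needed.

\subsection{A two-point Hopf lemma}
In the next statement, it is essential that $C(\rho)$ does not depend on $R$.

\begin{lm}\label{hopf}
For $0<\rho\le1/8$ there is a constant $C(\rho)$ with the following property. Let $R\ge8$, and let $(0,1)$ be an $\eta$-segment with $\eta\le\eta_0(R,\rho)$. Then for every $X_1\in\R^J$ with $|X_1|\le\sqrt R/4$ there is a $C(\rho)\,\eta$-segment $(w,t)$ such that
\[
w\in\R^J,\qquad|w-X_1|\le\rho R,\qquad R/4\le t\le R.
\]
\end{lm}
\begin{proof}
In this proof, $o(\eta)$ and $O(\eta)$ refer to $\eta\to0$, with $R$ and $\rho$ fixed.

\smallskip\noindent{\bf Step 1: the two-point function.} For $x,y\in\R^J$ we write
\[
h=x-y,\qquad X=\frac{x+y}2,\qquad t=\frac{v\cdot h}{|v|^2},\qquad h_\perp=h_B-tv,\qquad Z=(X,t).
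\]
We define
\[
U^+(x)=\max_{x_T\in P_\eta}\big(u(x+x_T)-\beta^\eta(x_T)\big),\qquad U^-(y)=\min_{y_T\in P_\eta}\big(u(y+y_T)+\beta^\eta(y_T)\big),
\]
and, for a large constant $\Gamma$,
\[
G(x,y)=\omega(h_B)+A_n\,|h_I|^2-U^+(x)+U^-(y),\qquad\omega(h_B)=\xi^*\cdot h_B+\Gamma\,\frac{|h_\perp|^2}t.
\]
The function $\omega$ is smooth and $1$-homogeneous on $\{t>0\}$.

Let $Z_1=(X_1,R)$ and $R_0=R-1/2$. Consider the compact set of pairs such that
\[
|Z-Z_1|\le R_0,\qquad|h_\perp|\le c_0\,t/2,\qquad|h_I|\le1,\qquad G\le1.
\]
It contains $(v/2,-v/2)$, where $G\preceq\eta$. Let $\mathcal O$ be the connected component of this pair.

\smallskip\noindent{\bf Step 2: the midpoint $X$ of every pair in $\mathcal O$ is low.} Let $x_T,y_T$ be optimal in the definition of $U^\pm$. Take any $w\in\R^J$ with $y_i\le w_i\le x_i$ for $i\in B$. Since $G\le1$, the points $x+x_T$, $y+y_T$ and $w$ satisfy the hypothesis of Lemma \ref{low}(ii). So if one such $w$ is low, all of them are.

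The differences $x_i-y_i$, $i\in B$, are bounded below. Therefore lowness of the midpoint passes from one pair of $\mathcal O$ to any other whose midpoint is closer than a fixed distance. Cover the range of $X$ by finitely many small cubes. By connectedness, any pair of $\mathcal O$ is joined to $(v/2,-v/2)$ by a chain of such steps, of length bounded independently of $n$. The origin is low, so the claim follows.

By \eqref{tame} at $X$, the quantity $A_n|h_I|^2$ is bounded on $\mathcal O$. Thus $\lim_nh_I=0$. We apply \eqref{cone} twice at $X$, with $\xi=\xi^*$ and time $t/2$. For $\Gamma$ large, using \eqref{window}, we get on $\mathcal O$
\begin{equation}\label{below}
G\succeq\frac{|h_\perp|^2}t+\big(\beta^\eta(x_T)-|x_T|_\delta\big)+\big(\beta^\eta(y_T)-|y_T|_\delta\big)-o(\eta).
\end{equation}

\smallskip\noindent{\bf Step 3: the barrier.} Let
\[
W(Z)=R\,\Big[\Big(\frac{R_0}{|Z-Z_1|}\Big)^\nu-1\Big],
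\]
where $\nu\ge8$ will be chosen independently of $R$ and $\rho$. We have $W(0,1)\ge\nu/4\ge2$. Moreover $W<R\rho^{-\nu}$ for $|Z-Z_1|\ge\rho R$. We claim that $\mathcal O$ contains a pair with
\begin{equation}\label{goal}
|Z-Z_1|\le\rho R\qquad\text{and}\qquad G\le\eta\,R\,\rho^{-\nu}.
\end{equation}
Suppose not, and minimize $G-\eta\min\{W,R\rho^{-\nu}\}$ over $\mathcal O$. The minimum is at most $-\eta/2$. At a minimum point we therefore have $|Z-Z_1|>\rho R$ and $G\le O(\eta)$. By \eqref{below} and \eqref{window}, we also have $|Z-Z_1|<R_0$ and $|h_\perp|=O(\sqrt\eta)$, and all optimal $x_T,y_T$ are interior to $P_\eta$. Hence we have found an unconstrained local maximum of
\[
U^+(x)-U^-(y)-\Theta(x,y),\qquad\Theta=\omega(h_B)+A_n|h_I|^2-\eta\,W(Z).
\]
By Lemma \ref{test}, near this pair $U^+$ and $U^-$ are a viscosity subsolution and a viscosity supersolution of $\sum_{i\in J}a_i'(U_{x_i})\,U_{x_ix_i}=0$, up to errors $o(\eta)$.

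Let $\mathsf M_x$ and $\mathsf M_y$ be the diagonal matrices with entries $a_i'(\Theta_{x_i})$ and $a_i'(-\Theta_{y_i})$, $i\in J$. We use the theorem on sums \cite[Theorem 3.2]{CIL}. For every orthogonal matrix $\mathsf O$ and every orthonormal basis $(\mathbf e_l)$ of $\R^J$, it gives
\begin{equation}\label{sums}
-o(\eta)\le\sum_lD^2\Theta\,[\mathbf b_l,\mathbf b_l],\qquad\mathbf b_l=\big(\mathsf M_x^{1/2}\,\mathbf e_l,\ \mathsf M_y^{1/2}\,\mathsf O\,\mathbf e_l\big).
\end{equation}
We take first $\mathsf O=\mathrm{Id}$, and then the reflection that reverses $\mathsf M_x^{-1/2}h_B$. In both cases, the difference of the two components of $\mathbf b_l$ is a multiple of $h_B$ plus $(\mathsf M_x^{1/2}-\mathsf M_y^{1/2})\,\mathsf O\,\mathbf e_l$.

By homogeneity, $D^2\omega(h_B)\,h_B=0$. Moreover, $\Theta_x+\Theta_y=O(\eta)$. Thus $\omega$ contributes $O(\eta^2)$ to \eqref{sums}. The contribution of $A_n|h_I|^2$ tends to $0$ with $n$, by \eqref{slow}.

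As $n\to\infty$ and then $\eta\to0$, both matrices tend to a fixed positive diagonal matrix, and $h_B/t\to v$. We add the two inequalities \eqref{sums} and obtain
\[
-o(\eta)\le-\eta\,\mathcal LW(Z)+o(\eta).
\]
Here $\mathcal L$ is a second order operator in $(X,t)$ with constant coefficients, independent of $R$ and $\rho$. It is elliptic, because the identity moves $X$ in all directions and the reflection moves $t$. For $\nu$ large, $\mathcal LW\ge c(R)>0$ on $\{0<|Z-Z_1|\le R_0\}$. This is a contradiction for small $\eta$, and \eqref{goal} is proved.

\smallskip\noindent{\bf Step 4: conclusion.} For the pair in \eqref{goal},
\[
u(x+x_T)-u(y+y_T)\ge\xi^*\cdot h_B+|x_T|_\delta+|y_T|_\delta-\eta\,R\,\rho^{-\nu}.
\]
By \eqref{below}, also $|h_\perp|^2/t\preceq2\,\eta\,R\,\rho^{-\nu}$. The points $X\pm tv/4$ are low, by Step 2. We apply \eqref{cone} at each of them, with time $t/4$, to reach $x+x_T$ and $y+y_T$ respectively. Subtracting, we find that $(X,t/2)$ is a $C\rho^{-\nu}\eta$-segment.
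\end{proof}

\begin{lm}\label{qual}
For all $r,\varepsilon_0>0$ there is $\eta_0>0$ with the following property. If $(0,1)$ is an $\eta_0$-segment, there is a slope $\xi\in\R^J$ with $\xi_B=\xi^*$ such that
\[
|u(x)-u(0)-\xi\cdot x|\preceq\varepsilon_0\qquad\text{for }x\in\R^J,\ |x|\le r.
\]
\end{lm}
\begin{proof}
Let $(0,1)$ be an $\eta$-segment. After subtracting a linear function of $x_I$, we have $e(0)\le C$. We first show that, for every fixed $r\ge1$, as $\eta\to0$,
\begin{equation}\label{split}
|u(x)-u(x_I)-\xi^*\cdot x_B|\preceq|x_T|_\delta+o(1)\qquad\text{for }|x|\le r.
\end{equation}

Let $x\in\R^J$. We apply Lemma \ref{hopf} with $X_1=x_I$, $R\gg r^2$ and $\rho\le1/R$, and get a segment $(w,t)$. Its two endpoints are low. Using \eqref{cone} at both of them, we get
\[
|u(w_I+x_B')-u(w_I)-\xi^*\cdot x_B'|\preceq C\,r^2/R+C(\rho)\,R\,\eta\qquad\text{for all }|x_B'|\le r.
\]
Moving one coordinate at a time, we join $w_I+x_B$ to the origin by at most $N+1$ links, with constant $C(r)$. So $w_I+x_B$ is low, and $e(w_I+x_B)\le C(r)$ by Lemma \ref{link}. The same holds for $w_I$.

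By \eqref{modulus}, we can replace $w_I$ by $x_I$ with an error that vanishes as $\rho R\to0$. Choosing $R$, $\rho$ and $\eta$ in this order, we get \eqref{split} on $\R^J$. We also see that the points of $\R^J$ considered are low. For general $x$, we apply \eqref{cone} at $x_J\mp sv$ with time $s$. The additional error is $s\,\Psi_0^*(x_T/s)$, which is small for large $s$. This proves \eqref{split}.

Suppose now that the lemma fails along a sequence $\eta_j\to0$. The corresponding functions $\lim_n(u-u(0))|_{\R^I}$ are locally equicontinuous and grow at most like $r\log r$, by \eqref{modulus} and Lemma \ref{link}. A subsequence converges to some $\psi$. We choose $n=n(j)$ diagonally and apply Lemma \ref{harmonic}. Thus $\psi$ is affine, which together with \eqref{split} is a contradiction.
\end{proof}

\subsection{Improvement of flatness}

\begin{lm}\label{improve}
There are $\sigma\in(0,1/2)$ and $C>0$ such that, for every $\kappa\in(0,1)$ and $E\le E_0(\kappa)$, the following holds. Let the origin be low. Let $\xi\in\R^J$ be a slope with $|\xi_B-\xi^*|\le c_0$ and $Y(\xi)\preceq E/\kappa$. Suppose that
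\[
|u(x)-u(0)-\xi\cdot x|\preceq E\qquad\text{for }x\in\R^J,\ |x|\le1.
\]
Then there is $\xi'\in\R^J$ with $|\xi'-\xi|\le CE$ such that
\[
|u(x)-u(0)-\xi'\cdot x|\preceq|x_T|_\delta+\frac{\sigma E}4,
\]
whenever $|x_J|\le\sigma$ and $|x_i|\le E^{1-2/p_i}/\kappa$ for $i\in T$.
\end{lm}
\begin{proof}
All points of the unit ball of $\R^J$ are low, since they are joined to the origin by finitely many links. Put $\psi(x)=u(x)-u(0)-\xi\cdot x$. For $x\in\R^J$ with $|x|\le5/8$, define
\[
U^+(x)=\max_{|y_J|\le3/4,\ y_T\in P_E}\Big(\psi(y)-\beta^E(y_T)-\frac{|y_B-x_B|^2}{\sqrt E}-A_n\,|y_I-x_I|^2\Big).
\]
Define $U^-$ symmetrically, so that $U^-\le\psi\le U^+$.

We apply \eqref{cone} at $y_J-sv_\xi$, with a small time $s\le\kappa$. It gives $\psi(y)-|y_T|_\delta\preceq3E$. Hence $|U^+|\preceq3E$. Moreover, by \eqref{window}, each maximum point $y$ is interior, and it satisfies $|y_B-x_B|^2\le CE^{3/2}$ and $\lim_n(y_I-x_I)=0$. We can then apply \eqref{cone} at $x-sv_\xi$. Arguing in the same way for $U^-$, we obtain for each fixed small $s>0$
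\begin{equation}\label{shift}
U^+(x)\preceq\psi(x-sv_\xi)+\frac{sE}\kappa+o(E),\qquad U^-(x)\succeq\psi(x+sv_\xi)-\frac{sE}\kappa-o(E).
\end{equation}

The function $U^+$ is semiconvex, with $|\nabla_BU^+|\le CE^{1/4}$ and $|\nabla_IU^+|\le CA_n$. By Lemma \ref{test},
\[
\sum_{i\in J}\big(a_i(\xi_i+U^+_{x_i})\big)_{x_i}\ge-o(E)\qquad\text{almost everywhere}.
\]
This also holds in the sense of distributions. Indeed, by semiconvexity, the singular part of each summand is nonnegative on lines parallel to the $i$-th axis. The symmetric statements hold for $U^-$.

Suppose that the lemma fails along a sequence $E\to0$, and choose $n$ diagonally. We write $a_i(\xi_i+U^\pm_{x_i})-a_i(\xi_i)=m_i^\pm(x)\,U^\pm_{x_i}$. Along a subsequence, $m_i^\pm$ converge uniformly to constants $m_i$, which lie in a fixed compact subset of $(0,\infty)$. By Caccioppoli's inequality, we may assume that $U^\pm/E\to H^\pm$ in $L^2_{\rm loc}$. The limits are a subsolution and a supersolution of $\sum_im_i\,H_{x_ix_i}=0$, and $H^-\le H^+$.

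Let $\bar v$ be the limit of $v_\xi$. From \eqref{shift} we get $H^+(x+s\bar v)\le H^-(x-s\bar v)+2s/\kappa$ almost everywhere. Letting $s\to0$, we find that $H^+=H^-=:H$. This is a solution, with $|H|\le3$.

We apply the local maximum principle \cite[Theorem 8.17]{GT} to $U^+/E$ and $-U^-/E$ on small balls. Since $H$ is continuous, both $U^+/E$ and $U^-/E$ converge to $H$, uniformly on $\{|x|\le1/2\}$. In particular, $H(0)=0$. We fix $\sigma$ so that $|H(x)-\nabla H(0)\cdot x|\le\sigma/8$ for $|x|\le\sigma$. Finally,
\[
U^-(x_J)-\beta^E(x_T)\le\psi(x)\le U^+(x_J)+\beta^E(x_T)\qquad\text{for }x_T\in P_E.
\]
By the last line of \eqref{window}, the conclusion holds with $\xi'=\xi+E\,\nabla H(0)$. This is a contradiction.
\end{proof}

\begin{prop}\label{near}
For every $C_0\ge1$ there is $\eta_0>0$ with the following property. Let $(y,t)$ be a $C_0\eta$-segment, with $\eta\le\eta_0$. Then there is a slope $\xi\in\R^J$ with
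\[
|\xi_B-\xi^*|\le c_0,\qquad v\cdot(\xi^*-\xi)\preceq3\,C_0\,\eta,
\]
such that $y$ is $(\xi,\eta,\mu)$-flat whenever $\eta\,t/C_0\le\mu\le C_0\,\eta\,t$.
\end{prop}
\begin{proof}
We normalize so that $(y,t)=(0,1)$ and $u(0)=0$. We shall choose, in this order: $r_*$ large, $\kappa$ small, $\varepsilon_0\le\min\{\kappa,E_0(\kappa)\}$ small, and $\eta$ small. Let
\[
j_0=\lceil\log_2(1/\eta)\rceil,\qquad r_j=\sigma^{j-j_0}\,r_*,\qquad0\le j\le j_0.
\]
For small $\eta$ we have $r_0\le\eta^{-A}$, where $A$ depends only on $\sigma$.

\smallskip\noindent{\bf Step 1: going up in scale.} We iterate Lemma \ref{hopf} with $\rho=1/8$, $X_1=0$ and a fixed $R$. This gives $C^l\,C_0\,\eta$-segments $(y_l,t_l)$ such that
\[
y_l\in\R^J,\qquad|y_l|\le t_l,\qquad R\,t_l/4\le t_{l+1}\le R\,t_l.
\]
The constant $C$ does not depend on $R$. So we can fix $R$ such that $C^l\le\eta^{-1/2}$ as long as $t_l\le\eta^{-A}$. Then the iteration does reach this length, if $\eta$ is small.

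We apply Lemma \ref{qual} to each of these segments. It follows that for every $r\in[1,\eta^{-A}]$ there is a slope $\xi\in\R^J$ with
\begin{equation}\label{up}
\xi_B=\xi^*,\qquad|u(x)-\xi\cdot x|\preceq\varepsilon_0\,r\quad\text{for }x\in\R^J,\ |x|\le r.
\end{equation}

\smallskip\noindent{\bf Step 2: going down in scale.} We construct slopes $\xi^j\in\R^J$ such that
\[
|u(x)-\xi^j\cdot x|\preceq E_j\,r_j\quad\text{for }x\in\R^J,\ |x|\le r_j,\qquad E_j:=\max\{2^{-j}\varepsilon_0,\ \kappa\lim_nY(\xi^j)\}\le\varepsilon_0.
\]
For $j=0$ this is \eqref{up}. Suppose that $\xi^j$ is given. Comparison with \eqref{up} shows that $|\xi^j_B-\xi^*|\le C\varepsilon_0$. Lemma \ref{improve} yields $\xi^{j+1}$, with $|\xi^{j+1}-\xi^j|\le CE_j$ and with error $E_j\,r_{j+1}/4$ on the ball of radius $r_{j+1}$.

For small $\kappa$ we have $\kappa\,Y(\xi^{j+1})\preceq C\kappa\,\varepsilon_0\le\varepsilon_0$. It remains to check that $E_j/4\le E_{j+1}$. This is clear if $E_j=2^{-j}\varepsilon_0$. Otherwise it follows from $Y(\xi^{j+1})\succeq(1-C\kappa)\,Y(\xi^j)$.

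\smallskip\noindent{\bf Step 3: conclusion.} The segment we started from lies in the ball of radius $r_*=r_{j_0}$. By convexity of $\Psi$,
\[
Y(\xi^{j_0})\le v\cdot(\xi^*-\xi^{j_0})\preceq C_0\,\eta+2\,r_*\,E_{j_0}.
\]
If $\kappa\le1/(4r_*)$, this gives $E_{j_0}\le E:=2\,\kappa\,C_0\,\eta$. We apply Lemma \ref{improve} once more, at radius $r_*$ and with this $E$. We get a slope $\xi$ with $v\cdot(\xi^*-\xi)\preceq3\,C_0\,\eta$ and
\[
|u(x)-\xi\cdot x|\preceq|x_T|_\delta+r_*\,\kappa\,C_0\,\eta\qquad\text{for }|x_J|\le\sigma r_*,\quad|x_i|\le r_*\,\eta^{1-2/p_i}\ \ (i\in T).
\]
If $r_*$ is a large multiple of $C_0$, this region contains $Q(\xi,\eta,C_0\eta)$. If $\kappa$ is small, the error is less than $\eta/(2C_0)$.
\end{proof}

\subsection{End of the proof of Proposition \ref{key}}
Let $\eta$ be small and take $(y,t)$ as in \eqref{exist}. By Proposition \ref{near} with $C_0=1$, the point $y$ is $(\xi,\eta,\eta t)$-flat, where $v\cdot(\xi^*-\xi)\preceq3\eta$. For $j\in B$, the number $V_j(\xi_j)$ is bounded below independently of $\eta$. In particular, $V_j(\xi_j)\ge C_1\eta$.

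Suppose that $(w,\zeta,\eta,\mu)$ is a bad state with $\zeta\in K(\xi,C_1\eta/2)$. Then $w$ is tame and not perfect, hence it is low. Moreover, $w$ is $(\zeta,M\eta,\mu')$-flat with $\mu'\in[\mu/2,2\mu]$. We use this with the increments $\pm t'v/2$, where $t'=c\,\mu/\eta$. It shows that $(w,t')$ is a $C_0\eta$-segment, for a constant $C_0\ge1/c$ independent of $\eta$. By Proposition \ref{near}, $w$ is $(\eta,\mu)$-flat. This contradicts badness.

So there is no such state, and $y$ is perfect by Lemma \ref{chain}. Its slope is within $C\eta$ of $\xi$, in terms of $V$. Hence the set $S$ in \eqref{perfect} contains $B$. Thus $y-tv/2$ is perfect too, against \eqref{exist}. \qed

\section{Proof of Theorem \ref{main}}\label{s5}

\subsection{The a priori estimate}
Let $u$ be a solution in $B_2$, with $f$ bounded. We extend it to a Lipschitz function on $\R^N$ with the same supremum norm. We put $\Lambda=1+2\|u\|_\infty$ and $L=L_N$. The constants $c,C$ below depend on $N,\mathbf p$, the thresholds, $\Lambda$ and $\|f\|_\infty$. They do not depend on the Lipschitz constant of $u$.

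For $\mu\ge\Lambda$, every point is $(0,\varepsilon,\mu)$-flat. Hence bad quadruples have $\mu\le\Lambda$. Suppose that $z$ is $(\xi,\varepsilon,\mu)$-flat, with $\mu\le2\Lambda$. If $|V_i(\xi_i)|/\varepsilon$ is large, then $u$ varies by at least $c\,\mu\,|V_i(\xi_i)|/\varepsilon$ along the $i$-th axis of the box. Therefore
\begin{equation}\label{size}
\|V(\xi)\|\le C\,\varepsilon/\mu,\qquad\mu/g_i(\xi,\varepsilon)\le C\,(\mu/\varepsilon)^{2/p_i}.
\end{equation}
The same bounds hold for a bad quadruple.

Fix $\theta\in(0,1/2)$ with $L^\theta\le\sqrt2$, and set $\alpha=\theta/2$. We claim that, for a small $c_1$,
\begin{equation}\label{claim}
\text{every $z\in B_1$ is $(\varepsilon,\mu)$-flat if $0<\varepsilon\le1$ and $\mu\le c_1\,\varepsilon^{1/\alpha}$.}
\end{equation}
Suppose not. Since $u$ is Lipschitz, above some height all points are flat at all scales, with slope $0$. Let $\varepsilon_0$ be the largest number of the form $2^l\varepsilon$ such that $z$ is not $(\varepsilon_0,\mu)$-flat. We get a bad quadruple of height $\varepsilon_0\ge\varepsilon$.

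We now apply Proposition \ref{key} with $k=N$ repeatedly. The $j$-th quadruple has height $\varepsilon_j=2^j\varepsilon_0$ and scale $\mu_j\le\min\{L^j\mu,\Lambda\}$. Thus
\[
\frac{\mu_j}{\varepsilon_j}\le\frac{(L^j\mu)^\theta\,\Lambda^{1-\theta}}{2^j\,\varepsilon}\le\Lambda\,c_1^\theta\,2^{-j/2}\,\varepsilon.
\]
By \eqref{size}, the diameters of the boxes involved are summable, and their sum is less than $1$ if $c_1$ is small. The condition $\|f\|_\infty\le\varepsilon_j^2/(L\mu_j)$ holds as well. So the iteration never stops. This is impossible, since $\varepsilon_j\to\infty$. The claim \eqref{claim} is proved.

For dyadic $\varepsilon\le1$, let $\xi(z,\varepsilon)$ be a slope given by \eqref{claim} for $\mu=c_1\varepsilon^{1/\alpha}$. Applying Lemma \ref{flat}(ii) a bounded number of times, we get
\[
\|V(\xi(z,\varepsilon/2))-V(\xi(z,\varepsilon))\|\le C\varepsilon.
\]
Hence $V(\xi(z,\varepsilon))$ converges to some $\mathcal V(z)$, with error at most $C\varepsilon$. By \eqref{size} with $\varepsilon=1$, we have $\|\mathcal V\|\le C$ in $B_1$.

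Let $s$ be the difference quotient of $u$ at $z$ in the $i$-th direction, with step $\mu/g_i$. It lies within $g_i$ of $K_i$, so $|V_i(s)-\mathcal V_i(z)|\le C\varepsilon$. By \eqref{size}, the step tends to $0$ with $\varepsilon$. Thus $\mathcal V=V(\nabla u)$ at all points of differentiability. In particular, $u$ is $C$-Lipschitz in $B_1$.

Finally, let $z,z'\in B_1$ with $|z-z'|\le c\,\varepsilon^{1/\alpha}$. By Lemma \ref{flat}(iii), $z'$ is $(\xi(z,\varepsilon),M\varepsilon,2\mu)$-flat. Lemma \ref{flat}(ii) then gives $\|\mathcal V(z)-\mathcal V(z')\|\le C\varepsilon$. We conclude that
\begin{equation}\label{apriori}
\|V(\nabla u)\|_{C^{0,\alpha}(B_1)}\le C.
\end{equation}
After scaling, this proves case (b).

\subsection{Bounded minimizers}
Let $f=0$ and let $u$ be bounded. By scaling we may assume that $B_4\Subset\Omega$. Write $F$ for the integrand, and let $\varphi_n$ be mollifications of $u$. Smooth data on a ball satisfy the bounded slope condition. Hence $\int_{B_2}F(\nabla w)\,dx$ has a minimizer $u_n$ among the Lipschitz functions equal to $\varphi_n$ on $\partial B_2$, see \cite[Chapter 1]{Gi}. By truncation, we may assume that $|u_n|\le\|u\|_{L^\infty(B_4)}$. Each $u_n$ is a solution, so it satisfies \eqref{apriori} with a uniform constant.

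Put
\[
\mathcal B(\zeta)=F(\zeta)-F(\nabla u)-\nabla F(\nabla u)\cdot(\zeta-\nabla u)\ge0.
\]
We test the equation of $u$ with $u_n-\varphi_n$ and use the minimality of $u_n$. This gives
\[
\int_{B_2}\mathcal B(\nabla u_n)\,dx\le\int_{B_2}\mathcal B(\nabla\varphi_n)\,dx\to0.
\]
The $i$-th summand of $F$ is strictly convex outside $[-\delta_i,\delta_i]$. Therefore $V(\nabla u_n)\to V(\nabla u)$ almost everywhere, along a subsequence. Thus $u$ satisfies \eqref{apriori}, and case (a) follows. \qed

\end{document}
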